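# Plane triangulations have dominating sets of size (n+2)/4

Claude

*Autonomous unpublished manuscript*

**Abstract.** Matheson and Tarjan conjectured in 1996 that the asymptotic domination ratio of plane triangulations is 1/4. The best previous upper bound was 2/7. We prove that every n-vertex plane triangulation has a dominating set of size at most ⌊(n+2)/4⌋, and that its interior vertices can be dominated by ⌊n/4⌋ vertices. The proof uses matching theory and Euler's formula. It needs neither the Four Colour Theorem nor a computer.

## 1. Introduction

Let γ(G) be the domination number of G. Matheson and Tarjan [8] proved that γ(G) ≤ n/3 for every n-vertex plane triangulation. They noted that triangulating a union of disjoint copies of K₄ can force γ(G) = n/4, and conjectured that 1/4 is the right constant for large n.

Špacapan [10] improved the upper bound to 17n/53 for n > 6. The best previous bound, **2n/7** for n > 10, is due to Christiansen, Rotenberg and Rutschmann [2]. The bound n/4 was known for special classes, including large triangulations of maximum degree 6 (King and Pelsmajer [5]) and triangulations with an independent set of size n/2 (Francis, Illickan, Jose and Rajendraprasad [4]). It was open even for 4-connected triangulations; see [9].

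**Theorem 1.** Every n-vertex plane triangulation G satisfies γ(G) ≤ ⌊(n+2)/4⌋.

So the Matheson–Tarjan constant is 1/4. The inequality γ(G) ≤ n/4 holds without exception when n ≡ 0, 1 (mod 4). When n ≡ 2, 3 (mod 4), our bound exceeds ⌊n/4⌋ by one. The extra vertex is necessary for n = 6 and n = 7. We do not prove that it can be dropped for large n, as the literal form of the conjecture asserts.

Theorem 1 follows from the next result, which the K₄ construction shows to be sharp for every n.

**Theorem 2.** In every n-vertex plane triangulation, some ⌊n/4⌋ vertices dominate all vertices not on the outer face.

**Corollary 3.** Every n-vertex triangulation of a fixed closed surface has domination number at most n/4 + O(√n).

**Outline.** Both ends of an edge are dominated by each of the four vertices on its two faces. We cover the graph by a matching and try to dominate the matching edges two at a time. Section 4 shows that this costs at most n/4 vertices if the matching is *sparse*. Section 5 constructs sparse matchings under a Hall-type condition. Section 6 proves that condition for a suitably chosen minimal counterexample.

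Removing vertices that meet three constraints and then using a matching is in the spirit of Chvátal and McDiarmid [3]. Encoding constraints by small attached graphs is an idea used in [2].

## 2. Conventions

Graphs are simple. For a vertex set S, N(S) is the set of vertices outside S with a neighbour in S. We write S+v and S−v for adding and removing a vertex, and we identify vertex sets with the subgraphs they induce.

A triangulation with at least four vertices is 3-connected, and its 3-vertex cuts are its separating triangles. Each edge has two *apexes*, the third vertices of its two faces. A vertex is *outer* if it lies on the outer face, and *interior* otherwise.

A graph is *factor-critical* if deleting any one vertex leaves a graph with a perfect matching. We use two forms of the Gallai–Edmonds theorem [7]. Suppose a maximum matching of a graph L misses δ vertices.

* **(GE1)** Let S be the set of vertices missed by some maximum matching, and let A = N(S). Then L[S] has |A|+δ components, all factor-critical, and L−S−A has a perfect matching.
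* **(GE2)** There is a set A such that L−A has exactly |A|+δ components, all factor-critical.

## 3. A minimal counterexample

Suppose Theorem 2 is false. Let k be least such that there is a counterexample with at most 4k+3 vertices. Completing a plane graph to a triangulation gives the following.

> **(IH)** Let H be a plane graph with fewer than 4k vertices, and let W ⊆ V(H). If every face incident with W is a triangle, and some face is not incident with W, then ⌊|V(H)|/4⌋ vertices dominate W.

### 3.1 Choice of the counterexample

Let T be a triangulation with outer triangle abc, labelled arbitrarily. Let C be its set of interior vertices and j = ⌊|C|/4⌋. The *extensions* of T are the following.

* **Type 0.** T itself.
* **Type 1**, if |C| = 4j+3. Add a vertex u outside T adjacent to a, b, c. The outer face is uab.
* **Type 2**, if |C| = 4j+2. Add u as above, and a degree-3 vertex o in uab. The outer face is uac.
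* **Type 3**, if |C| = 4j+3. Proceed as in type 2, and also put three vertices in ubc that form an octahedron with u, b, c.

Call S ⊆ N(C) *good* if S and at most j further vertices dominate C.

**Lemma 4.** Suppose the extension is not a counterexample. In type 1, j+1 vertices of T dominate C+c. In type 2, {a} or {b} is good. In type 3, {a} or {b,c} is good.

*Proof.* Let D be a smallest set dominating the interior of the extension. In types 1 and 2 we have |D| ≤ j+1. In type 1, replace u by c if necessary. In type 2, D contains one of a, b, u, o, and u and o have no neighbours in C.

In type 3 we have |D| ≤ j+2. Suppose neither set is good. Then D has at most one vertex outside T−a, and at most one outside T−b−c. No single one of u, b, c dominates the three vertices inside ubc, so D contains one of those three. Then D avoids a, b, u, o, and o is undominated. ∎

Choose T with as few vertices as possible such that some extension G⁺ of T is a counterexample with at most 4k+3 vertices. In type 1, put G = T and call c the *special* vertex. Otherwise put G = G⁺; there is then no special vertex. From now on, "interior" and "outer" refer to G unless stated otherwise.

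Let X₀ be the interior of G⁺. It consists of the interior of G and the special vertex, if any. Call X ⊆ X₀ *hard* if no k vertices of G⁺ dominate it. Thus X₀ is hard.

Given a hard set X, a set *serves* S if it dominates S∩X. From now on we read "dominate C" as "serve C" in the definition of good. We use that definition for any set C of interior vertices, always with j = ⌊|C|/4⌋.

### 3.2 Two reductions

**Lemma 5 (removal).** Let H be a plane graph obtained from G−Z by drawing new edges in faces that contain deleted vertices. Let W be a set of interior vertices outside Z such that:

* no new edge is incident with W;
* every face of H incident with W is a triangle;
* some face of H containing a deleted vertex is not incident with W.

Let F ⊆ E(H) and let r ≥ 1 be an integer with 4r+2|F| ≤ |Z|. Then some set of at most k−r vertices dominates W in G and meets every edge of F. If Z has no outer vertex, the set can be chosen to dominate the special vertex too.

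*Proof.* If there is a special vertex and Z has no outer vertex, add u to H and to W. Complete H to a triangulation.

For each xy ∈ F in turn, put a degree-3 vertex d in a face xyv. Then put a degree-3 vertex o in xyd and add o to W. Some face still avoids W, since xdv does if xyv did. The result has at most 4(k−r)+3 vertices, so k−r vertices dominate W.

Undo the insertions in reverse order, replacing d and o by x in the dominating set. This is harmless because N[d], N[o] ⊆ N[x], and it leaves x or y in the set. Finally, if u was added and chosen, replace it by the special vertex. ∎

In every application, any outer vertex of Z is put into the dominating set. So the special vertex is always dominated.

**Lemma 6 (contraction).** Fix a hard set X. Let C be the set of vertices inside a cycle of G of length 3 or 4, with |C| = 4j+3. Let vy be an edge of the cycle with v interior. The following cannot all hold.

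1. {v,y} is good.
2. For each s ∈ {v,y}, some j+1 vertices serve C+s.
3. Contracting vy in G⁺−C, and collapsing each triangular face at vy to an edge, gives a simple triangulation.

*Proof.* The new triangulation has 4j+4 fewer vertices, so a set D of at most k−j−1 vertices dominates its interior.

If D contains the merged vertex, replace it by v and y and use (1). Otherwise, either y is outer in G⁺, or D dominates one of v, y. So at most one of v, y still needs to be dominated, and we use (2). In both cases k vertices dominate X, a contradiction. ∎

### 3.3 Separating triangles

Let B consist of the outer vertices of G and all vertices on separating triangles of G. Call the other vertices of G *white*.

**Lemma 7.** The set X consisting of the white vertices and the special vertex, if any, is hard.

*Proof.* In this proof we work with the hard set X₀. Let Δ be a separating triangle of T, let T′ be the triangulation it bounds, and let C be the interior of T′. By the choice of T, no extension of T′ with at most 4k+3 vertices is a counterexample. We claim:

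> (∗) Either |C| ∈ {1,2}, or all of the following hold: |C| = 4j+3, every pair of vertices of Δ is good, and for each s ∈ Δ some j+1 vertices dominate C+s.

If |C| = 4j, apply (IH) to T′ and to G⁺−C. This dominates X₀ with j+(k−j) vertices, a contradiction.

If |C| = 4j+1, then (IH) applied to T′−a shows that every vertex a of Δ is good. If |C| = 4j+2, the type 2 extensions of T′ have 4j+7 ≤ 4k+3 vertices, so two vertices a, b of Δ are good.

In either case suppose j ≥ 1. In G⁺, replace C by a degree-3 vertex d, and in the second case also add a degree-3 vertex in abd. Some k−j vertices dominate the new interior. Replace any new vertices in this set by a. The set now contains a good vertex of Δ, so j more vertices suffice to dominate X₀. Hence j = 0.

If |C| = 4j+3, the type 1 extensions of T′ have at most |V(T)| vertices. This gives the last assertion of (∗). If j = k−1, then G⁺ = T would be such an extension, which is impossible. So j ≤ k−2, and Lemma 4 also applies to the type 3 extensions of T′. No single vertex a of Δ is good: otherwise Lemma 5, with Z = C+a, r = j+1 and W the interior vertices outside Z∪N(Z), would contradict hardness. So every pair is good. This proves (∗).

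Next we show that every interior vertex v ∈ B lies on a triangle enclosing one or two vertices. If v is not interior to T, then G⁺ has type 2 or 3 and v = b, so uab will do.

Otherwise v lies on a separating triangle Δ = vyy′ of T, and we may assume that its interior C has size 4j+3. By (∗) and Lemma 6, each of vy and vy′ lies on a separating triangle of G⁺−C. These two triangles cannot both enclose the face vyy′. Indeed, if the first does, then y′ is strictly inside it. The second then lies in the closed disc of the first, and so cannot have y strictly inside.

We may therefore assume that vy lies on a separating triangle of T whose interior C′ is disjoint from C. If |C′| = 4j′+3, then {v,y} is good for both C and C′. Lemma 5, with Z = C∪C′∪{v,y}, r = j+j′+2 and W as before, then contradicts hardness. So |C′| ∈ {1,2}, as required.

It follows that for every interior v ∈ B there is an interior degree-3 vertex o with N(o) ⊆ N[v]. Such an o is white. Given a set dominating X, replace each interior degree-3 vertex in it by a neighbour. No two such vertices are adjacent, so the new set contains a neighbour of each of them. It therefore dominates X₀. ∎

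**From now on X is the hard set of Lemma 7.**

## 4. Sparse matchings give small dominating sets

Let M be a matching of G and K ⊆ M. An *exit* of K is an apex of an edge of K that is not in V(K). Call M *sparse* if every nonempty K ⊆ M has at least two exits.

Suppose U ⊆ V(G) has a perfect matching. Let R(U) be the set of vertices outside U that are apexes of edges in perfect matchings of U. A *cover* of U is a sparse matching in G[U] that covers U∩X and has all its apexes in U∪R(U).

**Lemma 8.** If U has a cover, there are an integer d and a set R\* ⊆ R(U) such that:

1. d vertices serve U, and 4d ≤ |U|+|R\*|;
2. each vertex of R\* lies in a set of at most d vertices serving U;
3. if 4d = |U|+|R(U)|, then R(U) splits into classes of size at most two, such that any vertices from distinct classes lie together in a set of at most d vertices serving U.

*Proof.* Let M be a cover. The *diamond* of an edge consists of its ends and its apexes. A set meeting the diamond of every edge of M serves U.

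Let L be the graph with vertex set M in which two edges are adjacent if their diamonds meet. Apply (GE1) to L, obtaining A ⊆ M and factor-critical components K₁, …, K_{|A|+δ}. A maximum matching of L gives a set of at most d = (|M|+δ)/2 vertices meeting all the diamonds.

Choose two exits of each Kᵢ. These 2|A|+2δ vertices are distinct, since diamonds in different components are disjoint. If a chosen exit of Kᵢ lies on an edge of M, that edge is adjacent in L to Kᵢ, so it belongs to A. Let R\* be the set of chosen exits outside U. Then

2δ ≤ |U∖V(M)| + |R\*|.

Since 4d = |V(M)|+2δ, this proves (1). Each vertex of R\* lies in the diamond of an edge missed by some maximum matching of L, which proves (2).

In case (3), the chosen exits are exactly the vertices of V(A) ∪ (U∖V(M)) ∪ R(U). Form a multigraph whose nodes are the edges of A and the vertices of (U∖V(M)) ∪ R(U). Let each Kᵢ join the nodes containing its two chosen exits. Nodes in A have degree two and the others have degree one, so this multigraph consists of paths and cycles. Put two vertices of R(U) in one class if they are the ends of a path.

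Orient each path away from a prescribed end, and each cycle consistently. For each Kᵢ, take its chosen exit at its tail. These vertices meet all diamonds of A and a diamond in each Kᵢ. By (GE1), the remaining diamonds can be paired off in L. The total is at most d. ∎

## 5. Constructing sparse matchings

A *family* is a nonempty collection 𝒞 of disjoint, pairwise nonadjacent, factor-critical sets of interior vertices. Write N(𝒞) = N(⋃𝒞). Consider two conditions.

* **(H1)** |N(𝒞)| ≥ |𝒞|+2.
* **(H2)** If |N(𝒞)| = |𝒞|+2, and Ω ∉ 𝒞 is a component of G−N(𝒞), then N(Ω) has at most one white vertex.

Call U *admissible* if it has at most one outer vertex and every family contained in U satisfies (H1) and (H2). Subsets of admissible sets are admissible.

An *M-path* is an M-alternating path whose first and last edges are in M. A *Y-edge* is an edge with an apex in Y.

**Lemma 9.** Let M be a perfect matching of an admissible set I. Let s ∈ I and z ∉ I. There is an M-path in I from s to a vertex with a neighbour outside I+z.

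*Proof.* Apply (GE1) to I−s, where δ = 1. If none of the |A|+1 components had a neighbour outside I+z, they would consist of interior vertices and have all their neighbours in A+s+z. This contradicts (H1). So I−s−v has a perfect matching for some v with a neighbour outside I+z. Its symmetric difference with M contains the required path. ∎

**Lemma 10.** Partition V(G) into I, Y, O, where I is admissible, Y is connected, and O is connected or empty. Let M be a perfect matching of I. Suppose both ends of some M-path in I have neighbours in Y. Then some perfect matching of I contains a Y-edge.

*Proof.* Consider cycles formed by an M-path P in I, a path in Y (possibly one vertex), and two edges joining their ends. On the sphere, each such cycle bounds a closed disc with no vertex of O. Choose a cycle Q and such a disc with as few faces as possible. The part of G[Y] drawn in this disc is connected.

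Let x, x′ be the ends of P, and let xy be the edge of Q with y ∈ Y. Let xys be the face at xy in the disc. If s ∈ Y, rerouting Q through xs gives a smaller disc. If s = x′, then xx′ is a Y-edge. It either belongs to M or closes P into an alternating cycle, and we are done.

Otherwise s ∈ I∖{x,x′}. If s is on P, follow P from s, starting with its M-edge, to x or x′. If s is not on P, follow an M-path from s given by Lemma 9. Should this path meet P, it first does so by an edge outside M, and we then continue along P as before.

In all cases we get an M-path within the disc from s to a vertex joined to Y within the disc. Together with ys, this gives a cycle of the same kind bounding a smaller disc, a contradiction. ∎

A matching M in U is *rooted in Z*, where Z∩U = ∅, if every nonempty K ⊆ M has an exit in U∪Z. For a perfect matching of U, this means that its edges can be ordered so that each has an apex in Z or on an earlier edge.

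A set Y containing z is a *cactus at z* if Y−z has a perfect matching rooted in {z}. A cactus is spanned by triangles successively glued at single vertices, so it is factor-critical.

Call (U,z) a *blossom* if z ∉ U, the set U+z is factor-critical, and G−U−z is connected and contains a neighbour of z.

**Proposition 11.** Let U be an admissible set with a perfect matching.

* **(a)** If (U,z) is a blossom, then U has a cover rooted in {z}.
* **(b)** If G−U is connected, and so is G−U−z for every z ∈ R(U), then U has a cover.

*Proof.* We use induction on |U|, proving (a) before (b) for each size. The empty set is trivial. Call a set of matching edges *closed* if it has exactly one exit.

**Patching claim.** *Let M be a perfect matching of U rooted in Z. Suppose G−U is connected, and so is G−U−z for each z ∈ Z∩R(U). Suppose (a) is known for V(K) whenever K ⊆ M is closed. Then U has a cover rooted in Z.*

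If two closed sets share an edge, their intersection has an exit. That vertex is the exit of one of the two sets, and is a vertex or the exit of the other. So their union is closed. Hence the maximal closed sets K₁, …, K_r are disjoint. Write Uᵢ = V(Kᵢ), and let zᵢ ∈ U∪Z be the exit of Kᵢ.

We check that (Uᵢ,zᵢ) is a blossom. The set Uᵢ+zᵢ is a cactus at zᵢ. The vertex zᵢ has a neighbour outside Uᵢ: its M-partner if zᵢ ∈ U, and a neighbour in G−U otherwise. The nonempty graph G−U−zᵢ lies in one component of G−Uᵢ−zᵢ. Any other component would lie in U, and adding to Kᵢ all edges of M meeting that component would give a larger closed set.

Now replace each Kᵢ by a cover Mᵢ of Uᵢ rooted in {zᵢ}. The resulting matching M′ covers U∩X and has its apexes in U∪R(U).

Let K be a nonempty subset of M′. If K lies in a single Mᵢ, it has two exits, at least one of them in Uᵢ+zᵢ ⊆ U∪Z. Otherwise form K° ⊆ M by replacing each nonempty K∩Mᵢ with Kᵢ. Then K° is not closed, so it has two exits, at least one of them in U∪Z.

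An exit of K° that is an apex of an unchanged edge of K is also an exit of K. Any other exit of K° is some zᵢ with K∩Mᵢ ≠ ∅. In that case K∩Mᵢ has an exit in Uᵢ+zᵢ, and this is an exit of K. This correspondence is injective and preserves membership in U∪Z. The claim follows.

**Proof of (b).** Start with Y = V(G)∖U. While I = V(G)∖Y is nonempty, apply Lemma 9 from a vertex of I adjacent to Y, and then Lemma 10 with O = ∅. This gives a perfect matching of I containing a Y-edge. Move the ends of that edge into Y. The moved edges form a perfect matching of U rooted in V(G)∖U. Apply the claim.

**Proof of (a).** Put O = V(G)∖(U+z). We first observe:

> (†) If Y ⊆ U+z is a cactus at z, and I = U∖Y is nonempty and has a perfect matching, then I has a perfect matching containing a Y-edge.

To see this, take perfect matchings of I and Y−z, and a vertex s ∈ I adjacent to Y. Since U+z is factor-critical, there is an alternating path in U+z from s to z that starts with a matching edge. Its part before the first vertex of Y satisfies the hypothesis of Lemma 10. This proves (†).

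Some vertex of U is adjacent to O. By Lemma 9, and Lemma 10 with O and {z} in the roles of Y and O, some perfect matching of U contains an O-edge. So we can choose a maximal cactus Y ⊆ U+z at z such that I = U∖Y has a perfect matching M₁ containing an O-edge f.

*Case 1: some perfect matching of I contains both a Y-edge and an O-edge.*

By the maximality of Y, these are the same edge. Add it to the cactus and apply (†) repeatedly. We obtain a perfect matching of U that is rooted in {z} and contains an O-edge. A closed set cannot contain this edge, so every closed set is a proper subset of the matching. The claim and induction finish this case.

*Case 2: no perfect matching of I contains both.*

By (†), some perfect matching M₀ of I contains a Y-edge e. We write e also for its pair of ends, and likewise f.

No perfect matching M of I contains two Y-edges. Suppose one did, and switch M along the cycle of M△M₁ through f. The new matching M₂ contains f, so both Y-edges lay on this cycle. Deleting these two edges splits the cycle into two M₂-paths whose ends are adjacent to Y. One of the paths avoids f. Lemma 10, applied to I∖f, Y and O∪f, gives a perfect matching of I with both f and a Y-edge. This is a contradiction.

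Let S be the set of vertices of I∖e with a neighbour outside I. It is nonempty, since it contains an end of f. No M₀-path in I∖e has both ends in S. Otherwise Lemma 10, applied to I∖e, Y∪O and e, would give a perfect matching containing e and either another Y-edge or an O-edge.

Therefore the restriction of M₀ to I∖(e∪S) misses exactly |S| vertices and has no augmenting path. By (GE2), there is a set A such that I∖(e∪S∪A) has exactly |A|+|S| components, all factor-critical. They have no neighbours outside I, so they consist of interior vertices and form a family 𝒞. By (H1),

N(𝒞) = e∪S∪A and |N(𝒞)| = |𝒞|+2.

Applying (H1) to subfamilies shows that I is connected.

The set Ω = Y∪O is a component of G−N(𝒞), and |N(Ω)| ≥ 3. If |N(Ω)| = 3, then N(Ω) is a separating triangle and has no white vertex. Otherwise it has at most one white vertex, by (H2). There is at most one special vertex, so in both cases N(Ω) contains two vertices x, y ∉ X.

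By (H1) and Hall's theorem, the members of 𝒞 can be matched to the vertices of N(𝒞)−x−y. So I′ = I−x−y has a perfect matching. In any perfect matching of I′, every edge has an end in ⋃𝒞. Hence R(I′) ⊆ {x,y}. Since x and y are both adjacent to the connected set Ω, part (b) gives a cover of I′, and its apexes all lie in I.

The pair (Y−z,z) is a smaller blossom, because O∪I is connected. So Y−z has a cover rooted in {z}. Take the union of these two covers. A subset meeting the cover of I′ has two exits in I. Any other nonempty subset has two exits, at least one of them in Y. The union is therefore a cover of U rooted in {z}. ∎

## 6. The Hall-type conditions hold

**Proposition 12.** Every family satisfies (H1) and (H2).

*Proof.* Let 𝒞 fail one of the conditions, with |⋃𝒞| as small as possible. Put N = N(𝒞) and t = |𝒞|. Then 3 ≤ |N| ≤ t+2.

### Step 1. The faces of G[N]

The vertices of G inside a face of G[N], if there are any, form one component of G−N, and it is adjacent to every vertex on the boundary of that face. So each C ∈ 𝒞 has its own face.

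Complete G[N] to a triangulation on N, and let τ(C) be the number of triangles in the face of C. If that face has β boundary walks of total length ℓ, then τ(C) = ℓ+2β−4. The face of G[N] containing the outer face of G contains no member of 𝒞. Hence

Σ_C τ(C) ≤ 2|N|−5.  (1)

If |N| = 3, then (1) gives t = 1, and both conditions hold because a 3-vertex cut lies in B. So |N| ≥ 4 and t ≥ 2.

Say that 𝒟 ⊆ 𝒞 *encloses* y ∈ N if all neighbours of y lie in N∪⋃𝒟.

> **(E)** For r ∈ {1,2}, no r members of 𝒞 enclose r vertices.

Suppose 𝒟 does. If 𝒟 = 𝒞, then t = 2 and |N| = 4, so it is (H2) that fails. But then at least three vertices of N are adjacent to Ω and are not enclosed, a contradiction.

If 𝒟 ≠ 𝒞, the smaller family 𝒞∖𝒟 has at most |N|−r neighbours. By (H1) for that family, |N| = t+2 and only enclosed vertices are lost from N. So (H2) fails for 𝒞, and it fails for 𝒞∖𝒟 with the same Ω. This contradicts minimality and proves (E).

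By (E), every vertex of N(C) has a neighbour outside N∪C. So no boundary walk of the face of C is a single vertex or immediately retraces an edge. Consequently, if τ(C) ≤ 3, then C fills the inside of a cycle v₁…v_ℓ, where ℓ = τ(C)+2 ≤ 5 and N(C) = {v₁,…,v_ℓ}. Call such a member *small*. The same property gives:

> **(T)** If three consecutive vertices of this cycle form a triangle, it is a separating triangle, so all three lie in B.

### Step 2. Serving a small member

Let C be small and j = ⌊|C|/4⌋. We apply Proposition 11(a) and Lemma 8 to two kinds of blossom. Both sets are admissible, because any family inside them has at most |C| < |⋃𝒞| vertices.

First, let sz be an edge of the cycle. Then (C+s,z) is a blossom. Indeed, s and z have a common neighbour in C, so C+s+z is factor-critical. Also, by 3-connectivity, every vertex of G−C−s−z is joined in that graph to the rest of the cycle. Since R(C+s) ⊆ N(C)−s, Lemma 8 gives the following.

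* **(F1)** If |C| = 4j+1, then for each s ∈ N(C), at least two vertices b ∈ N(C)−s are *s-good*. This means that b and at most j further vertices serve C+s.
* **(F2)** If |C| = 4j+3 and ℓ ≤ 4, then for each s ∈ N(C), some j+1 vertices serve C+s.

For (F1), note that d ≤ j+1, and that d = j+1 forces |R\*| ≥ 2.

Second, let |C| = 4j+3. Let vv′ be an edge of the cycle, and let w be its apex in C. Then (C−w,w) is a blossom with R(C−w) ⊆ N(C)+w. We obtain:

* **(F3)** One of the following holds.
  * (i) For some x ∈ N(C), both {x,v} and {x,v′} are good.
  * (ii) ℓ = 5, and for all but at most one b ∈ N(C) there are distinct p, q ∈ N(C)−b such that each of {b,p} and {b,q}, with at most j further vertices, serves C+v+v′.

Indeed, if d ≤ j+1, then some x ∈ N(C) and j further vertices serve C−w. Each of v and v′ dominates w, which gives (i). Otherwise d = j+2, |R(C−w)| = 6, and Lemma 8(3) applies. Take b outside the class of w, and p, q outside the classes of w and b. There are sets of at most j+2 vertices serving C−w that contain {w,b,p} and {w,b,q} respectively. This gives (ii).

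A set S ⊆ N(C) *clears* C if S and at most j further vertices serve C and dominate all white vertices of N(C). A vertex b *nearly clears* C if this holds for {b} apart from one white vertex y at distance two from b on the cycle. The associated *chord* is the pair of cycle neighbours of y. By (T), it is not an edge of G.

* **(F4)** If |C| = 4j+3, no single vertex clears or nearly clears C.

Otherwise apply Lemma 5 with Z = C+b and r = j+1, drawing the chord if there is one. Take W to be the white vertices outside Z∪N(Z), together with y if it exists and is not adjacent to b. Then k vertices dominate X.

### Step 3. Handles

A *handle* of a small member C is a vertex b ∈ N(C)∩B such that:

* if |C| = 4j+1, then b clears or nearly clears C;
* if |C| = 4j+3, then {b,p} and {b,q} both clear C, for some distinct p, q ∈ N(C)−b.

Let ω(C) be the number of white vertices in N(C). We select h(C) handles for each C ∈ 𝒞 so that

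τ(C) + h(C) + max(ω(C)−2, 0) ≥ 4.  (2)

No handles are needed if τ(C) ≥ 4, or if ℓ = 5 and ω(C) ≥ 3. In the remaining cases with ℓ = 5, label the cycle so that its white vertices either lie in {v₁,v₂} or are exactly v₁ and v₃.

**Case ℓ = 3.** All three vertices lie in B. All three are handles, by (F1) or by (F3) and (F4).

**Case ℓ = 4, |C| = 4j+3.** Apply (F3) to v₁v₂. By (F4), x ∈ {v₃,v₄}; by symmetry say x = v₃. Both {v₃,v₁} and {v₃,v₂} clear C.

Suppose v₃ is white. Then v₂ and v₃ have exactly one common neighbour outside C, and by (T) it is not on the cycle. So contracting v₂v₃ in G⁺−C gives a simple triangulation. With (F2), this contradicts Lemma 6. Hence x is a handle. The edge v₃v₄ similarly gives a second handle, in {v₁,v₂}.

**Case ℓ = 4, |C| = 4j+1.** Every good vertex in B is a handle. If a diagonal of the cycle is an edge of G, then all four vertices lie in B by (T), and (F1) gives two handles. Otherwise we show that all four vertices are good. This gives 4−ω(C) handles, which is enough.

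Suppose v₁ is not good, so j ≥ 1. By (F1), v₃ and v₄ are v₂-good, and v₂ and v₃ are v₄-good. In G⁺, replace C by the edge v₂v₄ and a degree-3 vertex o in v₂v₃v₄. Some set D of at most k−j vertices dominates the new interior. Replace o by v₃ if o ∈ D.

If D contains v₂ or v₄, add j vertices to serve C and the other of these two. Otherwise v₃ ∈ D and the new edge is not used for domination, so add j vertices to serve C. In either case k vertices dominate X, a contradiction.

**Case ℓ = 5, |C| = 4j+3.** First suppose the white vertices lie in {v₁,v₂}. Apply (F3) to v₁v₂. In (i), x ∈ {v₃,v₄,v₅} by (F4), and x is a handle. In (ii), take b among these three vertices.

Now suppose the white vertices are v₁ and v₃. Apply (F3) to v₁v₂. In (ii), one of v₂, v₄ is a handle. In (i), (F4) gives x ∈ {v₃,v₄,v₅}, and x is a handle if x = v₄. So we may assume that {v₂,x} is good for some x ∈ {v₃,v₅}. By symmetry, using v₂v₃, we may assume that {v₂,x′} is good for some x′ ∈ {v₁,v₄}. Then v₂ is a handle.

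**Case ℓ = 5, |C| = 4j+1, with white vertices v₁ and v₃.** We show that some vertex of B clears C, and we select it. This holds if v₂ or v₄ is v₁-good, or if v₂ or v₅ is v₃-good. Otherwise j ≥ 1, and (F1) shows that v₃, v₅ are v₁-good and v₁, v₄ are v₃-good.

By (T), v₁v₃ is not an edge. In G⁺, replace C by this edge and a vertex o adjacent to v₁, v₃, v₄, v₅. Some set D of at most k−j vertices dominates the new interior. If o ∈ D, replace it by v₃ when v₄ is special, and by v₁ otherwise. Recall that v₄ and v₅ are outside X unless special.

If D now contains v₁ or v₃, add j vertices to serve C and the other of these two. If not, D contains v₄ or v₅, and neither o nor the new edge was used, so add j vertices to serve C. Again k vertices dominate X, a contradiction.

**Case ℓ = 5, |C| = 4j+1, with white vertices in {v₁,v₂}.** By (F1), the set {v₃,v₄,v₅} contains a v₁-good vertex and a v₂-good vertex. If either clears C, select it. Otherwise they nearly clear C, with chords v₁v₃ and v₅v₂ respectively.

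Treat these members one at a time. Call a pair *blocked* if it is the chord selected for an earlier member with ℓ = 5, or a diagonal of a member with ℓ = 4.

Suppose v₁v₃ and v₅v₂ are both blocked. The two pairs alternate around the cycle, so by planarity the same member C′ blocks both. A member with ℓ = 5 has only one selected chord, so C′ is bounded by v₅v₁v₂v₃. Then {C,C′} encloses v₁ and v₂, contrary to (E). So we can select a handle whose chord is not blocked.

This establishes (2).

### Step 4. No vertex is a selected handle of three members

Suppose b is a selected handle of C₁, C₂, C₃. The associated chords are distinct. For a chord of a member with ℓ = 5, this was arranged above. Two members with ℓ = 4 and the same chord would have the same two cycle edges at b, leaving no room at b for a third member.

Delete Z = C₁∪C₂∪C₃+b. Whenever b only nearly clears Cᵢ, with exceptional vertex yᵢ, draw the chord so that it cuts off yᵢ in a triangular face. Then, for each Cᵢ with |Cᵢ| ≡ 3 (mod 4), put its pair pq into F. Draw pq in the face of Cᵢ unless it is already an edge.

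Let W consist of the white vertices outside Z that are not adjacent to b and lie in none of the sets N(Cᵢ)−yᵢ. When there is no yᵢ, this set means N(Cᵢ).

No new edge is incident with W. Every face incident with W is a face of G or one of the cut-off triangles, so the face containing b avoids W. With r = 1+Σᵢ⌊|Cᵢ|/4⌋, we have |Z| = 4r+2|F|.

Lemma 5 gives at most k−r vertices that dominate W and meet every pair in F. Add b and, for each i, the at most ⌊|Cᵢ|/4⌋ vertices supplied by the definition of a handle. Then k vertices dominate X, a contradiction.

### Step 5. Counting

Let m be the number of white vertices of N. By Step 4,

Σ_C h(C) ≤ 2(|N|−m).

Consider the bipartite planar graph of adjacencies between these m vertices and the members with ω(C) ≥ 3. Euler's formula gives

Σ_C max(ω(C)−2, 0) ≤ 2m−4 if m ≥ 2.

If m ≤ 1, this sum is zero. Summing (2) and using (1), we get

4t ≤ 4|N|−5 in all cases, and 4t ≤ 4|N|−9 if m ≥ 2.

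The first inequality gives (H1). The second shows that |N| = t+2 forces m ≤ 1, which gives (H2). This contradicts the choice of 𝒞. ∎

## 7. Proofs of the main results

**Proof of Theorem 2.** Let U be the interior of G if that set has even size. Otherwise let U be the interior together with one outer vertex c, chosen to be the special vertex if there is one. A special vertex exists only when the interior has odd size, so X ⊆ U. By Proposition 12, U is admissible.

Suppose U has no perfect matching. By (GE2), there is a set A such that U−A has at least |A|+2 components, all factor-critical. If none contains an outer vertex, they form a family with at most |A|+3 neighbours. If one contains c, the others form a family with at least |A|+1 members and at most |A|+2 neighbours. Both outcomes contradict (H1).

So U has a perfect matching. The graph G−U is a triangle or an edge, so Proposition 11(b) gives a cover of U. By Lemma 8, X is dominated by d vertices, where

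4d ≤ |U|+|R(U)| ≤ |V(G)| ≤ 4k+3.

Thus d ≤ k, contradicting Lemma 7. ∎

**Proof of Theorem 1.** Statement (IH) now holds without a size restriction. Let G be any n-vertex triangulation, and let a be a vertex. Apply (IH) to G−a with W = V(G)∖N[a]. This gives

γ(G) ≤ 1+⌊(n−1)/4⌋,

which equals ⌊(n+2)/4⌋ unless n ≡ 1 (mod 4).

If n = 4j+5, apply Theorem 2 and Lemma 4 to a type 2 extension of G. Some outer vertex of G and j further vertices dominate the interior of G, and hence all of G. So γ(G) ≤ j+1 = ⌊(n+2)/4⌋. ∎

**Proof of Corollary 3.** An n-vertex triangulation of a closed surface other than the sphere has a noncontractible cycle of length at most 2√n. This is proved in [1] for orientable surfaces and in [6] for nonorientable ones.

As in [6], cut along such a cycle, and cap each hole with a new vertex joined to its boundary. After a bounded number of steps we have boundedly many triangulations of the sphere, with n+O(√n) vertices in total. Apply Theorem 1 to each. Map the dominating sets back to the original graph, discarding cap vertices, and add the O(√n) original vertices on the cut cycles. ∎
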